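\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\B}[1]{\boldsymbol{#1}}
\newcommand{\step}[2]{\par\smallskip\noindent\underline{\it Step~#1.}\ \emph{#2}\par\noindent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{Int}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\begin{document}

\title[Planar homeomorphisms in second order Sobolev spaces]{The approximation of planar homeomorphisms in second order Sobolev spaces}
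\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar homeomorphism of class $W^{2,p}$, $1\le p<\infty$, is a strong $W^{2,p}$ limit of smooth diffeomorphisms with the same image and the same boundary data. No assumption is made on the domain or on the Jacobian. This solves the planar case of the Ball--Evans approximation problem in second order Sobolev spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
A question of Ball and Evans~\cite{Ball} asks whether a Sobolev homeomorphism can be approximated in norm by diffeomorphisms. It comes from non-linear elasticity, where deformations must be injective, and it is difficult because convolution does not respect injectivity.

Starting with Toupin~\cite{T}, many models of elasticity also contain the second gradient of the deformation, a typical energy being
\begin{equation}\label{energy}
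\int_\Omega \Psi(Df)+|D^2f|^p\,.
\end{equation}
For these models the question has to be asked in $W^{2,p}$. If $f$ is $C^1$ with positive Jacobian, as happens for maps of finite energy when $p>2$ and $\Psi$ blows up fast enough under compression~\cite{HK}, then convolution does work. Without such a non-degeneracy, what is known in the plane can be collected as follows.

\begin{theorem}\label{known}
Let $\Omega\subseteq\R^2$ be a domain and let $f:\Omega\to f(\Omega)\subseteq\R^2$ be a homeomorphism.
\begin{itemize}
\item[(i)] If $f\in W^{1,p}$, $1\le p<\infty$, then $f$ is a strong $W^{1,p}$ limit of diffeomorphisms.
\item[(ii)] If $|\Omega|<\infty$, $f\in W^{2,1}$ and $\det Df>0$ a.e., then for every $\delta>0$ there are a locally finite union of squares $N$, with $|N|<\delta$, and a diffeomorphism $g$ defined on $\Omega\setminus N$, with $\|f-g\|_{W^{2,1}(\Omega\setminus N)}<\delta$.
\end{itemize}
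\end{theorem}

The first statement is due to Iwaniec, Kovalev and Onninen~\cite{IKO,IKO2} for $p>1$, and to Hencl and Pratelli~\cite{HP} for $p=1$. The whole $W^{1,p}$ closure of planar diffeomorphisms was then described by Iwaniec and Onninen~\cite{IO} and by De Philippis and Pratelli~\cite{DPP}. A three-dimensional version of~(i) has been announced in~\cite{OA}. The second statement is due to Campbell and Hencl~\cite{CH}, who leave open the treatment of the set $N$ and the removal of the assumption on the Jacobian. More recently, D'Onofrio~\cite{D} studied the smoothing in $W^{2,1}$ of uniformly non-degenerate piecewise quadratic maps. The approximation of $W^{2,p}$ homeomorphisms is Open problem~6 in Hencl's survey~\cite{H}. As far as we know, it was not settled in the plane for any value of $p$.

\subsection{Main results}
We give a positive answer in the plane for all finite exponents. Throughout the paper, diffeomorphisms are of class $C^\infty$.

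\begin{main}[Approximation in $W^{2,p}$]\label{A}
Let $1\le p<\infty$, let $\Omega,\B\Omega\subseteq\R^2$ be open, and let $f:\Omega\to\B\Omega$ be a homeomorphism of class $W^{2,p}_{\rm loc}$. For every $\delta>0$ there is a diffeomorphism $g:\Omega\to\B\Omega$ such that $g-f\in W^{2,p}_0(\Omega;\R^2)$ and
\[
\|g-f\|_{W^{2,p}(\Omega)}+\|g-f\|_{L^\infty(\Omega)}<\delta\,.
\]
\end{main}

Since $W^{2,p}$ embeds in $W^{1,2p}$, the following consequence is immediate.

\begin{corol}
Let $\Omega\subseteq\R^2$ be a bounded Lipschitz domain, let $f_0\in W^{2,p}(\Omega;\R^2)$ be a homeomorphism, and let $\Psi$ be continuous with $0\le\Psi(A)\le C(1+|A|^{2p})$. In the class $f_0+W^{2,p}_0$, the energy~\eqref{energy} has the same infimum among homeomorphisms and among diffeomorphisms.
\end{corol}

\begin{remark}
Our construction gives no bound on $g^{-1}$ or on negative powers of $\det Dg$, so it does not cover densities $\Psi$ which blow up under compression. We also make no claim in dimension three or higher.
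\end{remark}

\subsection{Organisation of the paper and structure of the proof}
Section~\ref{sec:prel} contains the tools. In Section~\ref{sec:flat} we make $f$ smooth outside a totally disconnected closed set $F$, and in Section~\ref{sec:rem} we remove $F$. Theorem~\ref{A} is deduced in Section~\ref{sec:end}.

It is enough to modify $f$ with a \emph{bounded} increase of $\int|D^2f|^p$ on an open set where this integral is small, and with an arbitrarily small error elsewhere. The first modification takes place on the balls where $f$ is close to a non-constant affine map, possibly of rank one. The set $F$ consists of the points which these balls do not reach. Near $F$ the map need not resemble an affine map at any scale.

To remove $F$ we follow the main idea of~\cite{DPP}. One draws a fine \emph{arrival grid} in the target, transversal to the images of the curves on which the map is under control. These images do not cross, so they are ordered along each side of the grid, and the map can be redefined on the grid and then cell by cell. For us the controlled curves are the images of segments along which the map is almost affine, and they cut the grid and its cells into strips. We cannot replace them by segments, as is done in~\cite{DPP}, because corners are too expensive at second order. We leave them untouched and work only in the strips where the map is far from affine. There the Gagliardo--Nirenberg inequality bounds $\int|Df|^{2p}$ by the second order energy, and this pays for any cut-off at the scale of the grid. Harmonic functions let us make the map smooth over a neighbourhood of the grid of definite thickness. We then squeeze what is left of each strip almost to a point, after which \emph{any} smooth filling has negligible energy.

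Other known ideas enter the proof. The harmonic replacement on counter-images of convex sets comes from~\cite{IKO,IKO2}. The ``opening'' in Lemma~\ref{local} is due to Brezis and Li~\cite{BL}, see also~\cite{BPV}. The integration by parts in Lemma~\ref{comp} is in the spirit of Bourdaud~\cite{Bo}, and the estimate on $f(F)$ is a simple relative of the Morse--Sard theorem of~\cite{BKK}. The perturbation of the grid is an elementary case of Thurston's jiggling~\cite{Th}.

\section{Some preliminary definitions and facts}\label{sec:prel}

The exponent $p$ is fixed, and the constants $C,c>0$ depend only on $p$ and on the parameters which are mentioned. Points and sets of the target are written in bold. Matrices carry the operator norm, similarities preserve the orientation, and $J(u,v)=\det D(u,v)$. A homeomorphism $k$ is \emph{smooth over} a set $\B A$ if it is a diffeomorphism near each point of $k^{-1}(\B A)$. We set
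\[
\E(w)=|D^2w|^p+|Dw|^{2p}\,.
\]

\subsection{Flat balls and good squares}
Recall that, in the plane, $W^{2,p}$ is an algebra which embeds in $C^0\cap W^{1,2p}$, also for $p=1$.

\begin{defin}[Flat ball]
For a ball $B$ of radius $r$ we let
\[
[H]_B=r\Big(\frac1{|B|}\int_B|H|^p\Big)^{1/p},\qquad e_w(B)=[D^2w]_B\,,\qquad A_w(B)=\frac1{|B|}\int_BDw\,.
\]
We say that $B$ is \emph{$\eps$-flat} for $w$ if $e_w(B)<\eps|A_w(B)|$.
\end{defin}

Let $L_B$ be the affine map with gradient $A_w(B)$ and with the same mean as $w$ on $B$. The Sobolev--Poincar\'e and Gagliardo--Nirenberg inequalities give
\begin{gather}
\|w-L_B\|_{L^\infty(B)}+[Dw-A_w(B)]_B\le Cr\,e_w(B)\,,\label{SP}\\
\int_B|Dw|^{2p}\le C(\osc_Bw)^p\Big(\int_B|D^2w|^p+r^{2-2p}(\osc_Bw)^p\Big)\,.\label{GN}
\end{gather}

\begin{lemma}\label{square}
Let $w\in W^{2,p}(4B)$, $A=A_w(4B)$ and $e=e_w(4B)$. There is a closed square $Q$, with sides of any prescribed direction, such that $B\subseteq Q\subseteq3B$ and the following holds.
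\begin{itemize}
\item[(i)] If $B'=B(z,r')\subseteq Q$ and $r'\ge\dist(z,\partial Q)/4$, then $|A_w(B')-A|+e_w(B')\le Ce$.
\item[(ii)] There is $w^\sharp\in W^{2,p}(4B)$, equal to $w$ outside $\Int Q$, with $e_{w^\sharp}(4B)\le Ce$. In $\Int Q$ it is smooth and $|Dw^\sharp-A|\le Ce$. If $w$ is $C^1$ near a point, then so is $w^\sharp$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $B=B(0,1)$, and let the directions be those of the axes. For $|y|<2$ set $\varphi(y)=\int_{-2}^2(|Dw-A|^p+|D^2w|^p)(x,y)\,dx$, and $\varphi=0$ elsewhere. Define $\tilde\varphi$ likewise with vertical lines. Both functions have integral at most $Ce^p$. Hence there is $\sigma\in(1,2)$ such that their maximal functions are at most $Ce^p$ at $\pm\sigma$. Let $Q=[-\sigma,\sigma]^2$. A ball as in~(i) lies within distance $5r'$ of a side, say of $\{y=\sigma\}$, and $|Dw(x,y)-A|^p\le C\varphi(y)$ a.e.\ by the one-dimensional embedding. Thus $\int_{B'}|Dw-A|^p\le Cr'^2e^p$ and $\int_{B'}|D^2w|^p\le Cr'e^p$, which gives~(i).

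Take a Whitney covering of $\Int Q$ by balls $B_i=B(z_i,\dist(z_i,\partial Q)/4)$, with a partition of unity $\zeta_i$ supported in $B_i/2$. Let $w^\sharp=w-\sum\zeta_i(w-L_{B_i})$. By~\eqref{SP} the series converges in $W^{2,p}_0(\Int Q)$, with norm at most $Ce$. In $\Int Q$ one has $w^\sharp=\sum\zeta_iL_{B_i}$, so the bound on the gradient follows from~(i) and~\eqref{SP}. If $w$ is $C^1$ near $z\in\partial Q$, the same formula shows that $Dw^\sharp$ tends to $Dw(z)$ at $z$.
\end{proof}

\begin{lemma}\label{comp}
Let $\gamma\in W^{2,p}(\R)$, let $\zeta\in C^1_c(\R^2;[0,1])$, and let $w$ be a scalar function, smooth near $\spt\zeta$. Then
\[
\int\zeta\,|\gamma''(w)|^p|Dw|^{2p}\le C\|\gamma''\|_{L^p}^p\int_{\spt\zeta}\E(w)+|D\zeta|^{2p}\,.
\]
Moreover, on a fixed ball, $\|\gamma\circ w\|_{W^{2,p}}\le C(M)\|\gamma\|_{W^{2,p}}$ whenever $\|w\|_{W^{2,p}}\le M$.
\end{lemma}
\begin{proof}
Let $\Gamma(s)=\int_0^s|\gamma''|^p$. The left-hand side is $-\int\Gamma(w)\,{\rm div}(\zeta|Dw|^{2p-2}Dw)$, and Young's inequality gives the first claim. The second follows for smooth $\gamma$ and $w$ after extending $w$. The general case is obtained by approximating first $w$ and then $\gamma$.
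\end{proof}

\subsection{Monotone maps}
From now on $\Omega$ and $\B\Omega$ are connected. We call $g:\Omega\to\B\Omega$ \emph{monotone} if it is continuous and proper, has degree one, and has connected fibres $g^{-1}(\B P)$. The counter-image of a compact connected set is then connected. By the additivity of the degree, a continuous proper map is monotone if and only if
\begin{equation}\label{deg}
\deg(g,D,\B P)=1\qquad\text{for all open $D\Subset\Omega$ and all $\B P\in g(D)\setminus g(\partial D)$.}
\end{equation}
In particular, a proper map which is a uniform limit of monotone maps is monotone.

\begin{lemma}\label{glue}
Let $f$ be monotone and let $D\subseteq\Omega$ be a closed rectangle. Let $g$ be continuous, with $g=f$ outside $\Int D$ and $g(D)\subseteq f(D)$. Assume that, for each $\B P$, either $g^{-1}(\B P)=f^{-1}(\B P)$ or $g^{-1}(\B P)\cap D$ is connected. Then $g$ is monotone.
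\end{lemma}
\begin{proof}
Only the fibres need to be checked. Let $X=f^{-1}(\B P)\ne g^{-1}(\B P)$, so that $X$ meets $D$. If $X\subseteq D$, the new fibre is $g^{-1}(\B P)\cap D$. Otherwise, every component of $X\setminus\Int D$ meets $\partial D$, and therefore it meets the connected set $g^{-1}(\B P)\cap D$.
\end{proof}

\begin{lemma}\label{rankone}
Let $g\in W^{2,p}_{\rm loc}$ be monotone, let $\B G\subseteq\B\Omega$ be open, and let $G=g^{-1}(\B G)$. Assume that $g\in C^1(G)$ and $Dg\ne0$ in $G$. For every $\eps>0$ there is a diffeomorphism $h:G\to\B G$ with $h-g\in W^{2,p}_0(G)$, $\|h-g\|_{W^{2,p}(G)}<\eps$ and $|Dh-Dg|\le\eps|Dg|$.
\end{lemma}
\begin{proof}
By~\eqref{deg}, $J=\det Dg\ge0$ in $G$. Let $\Sigma=\{J=0\}\cap G$, fix $\B P\in\B G$, and call $X=g^{-1}(\B P)$. We write $g=(u,v)$ in orthonormal coordinates centred at $\B P$.

\step{I}{The shape of $X$.}
Near a point of $X$ we can choose the coordinates, in the target and in the domain, so that $\partial_xu>0$. Then $v=V(u,y)$, with $V$ of class $C^1$ and non-decreasing in $y$. Locally, $X=\{u=0,\ y\in I\}$ for an interval $I$. For $y<y'$ in $I$, the function $V(\cdot,y')-V(\cdot,y)\ge0$ vanishes at $0$, so $\partial_1V(0,\cdot)$ is constant on $I$. Hence the range of $Dg$ is constant along $X$, and we can fix coordinates in the target so that $Du\ne0$ on all of $X$.

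Let $\sigma$ be the component of the $C^1$ curve $\{u=0,\ Du\ne0\}$ which contains $X$. We orient it so that $(\varphi\circ\sigma)'$ has the sign of $J(u,\varphi)$ for every $\varphi$. Then $v\circ\sigma$ is non-decreasing. Suppose that $\sigma$ is closed. Then $\sigma=X$, and on a thin neighbourhood $N$ of $X$ one has $\int_N\chi(u)J(u,v)=0$ for all $\chi$ supported near $0$. Thus $J=0$ near $X$. This is absurd, since by~\eqref{deg} the image of a neighbourhood of $X$ contains a disc. So $\sigma$ is an open arc and $X=\sigma([a,b])$. Moreover, there are $a''<a'<a$ and $b<b'<b''$ such that $J>0$ on $\sigma([a'',a']\cup[b',b''])$.

\step{II}{A perturbation which increases the Jacobian on $\Sigma$.}
Take $\varphi\in C^\infty_c(G)$ with $\spt\varphi\cap\{u=0\}\subseteq\sigma((a'',b''))$ and $(\varphi\circ\sigma)'>0$ on $[a',b']$. By compactness, $J(u,\varphi)>0$ on $\Sigma\cap\spt\varphi\cap\{|u|\le\delta\}$ for some $\delta>0$. Let $\chi\ge0$ be smooth and supported in $(-\delta,\delta)$, with $\chi(0)>0$. The map $w_{\B P}=(0,\chi(u)\varphi)$ is in $C^1_c\cap W^{2,p}$. The function
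\[
\cof Dg:Dw_{\B P}=\chi(u)J(u,\varphi)
\]
is non-negative on $\Sigma$ and positive on $X$. The support of $w_{\B P}$ can be taken as close to $X$ as we wish. Hence a suitable locally finite sum $w$ of such maps satisfies $\cof Dg:Dw>0$ on $\Sigma$.

\step{III}{Conclusion.}
For $\theta\in C^\infty(\B G)$ positive, let $\tilde g=g+\theta(g)w$ and $M={\rm Id}+w\otimes D\theta(g)$. Then
\[
\det D\tilde g=\det M\,\big(J+\theta\cof Dg:M^{-1}Dw+\theta^2\det(M^{-1}Dw)\big)\,.
\]
On a given compact set this is positive as soon as $\theta$ and $|D\theta|$ are small enough. We take $\theta=\sum c_i\theta_i$, where $\theta_i$ is a locally finite partition of unity in $\B G$ with compact supports and the $c_i>0$ are very small. Then $\det D\tilde g>0$, and $\tilde g-g$ is as small as we wish in $W^{2,p}_0(G)$ and in the fine $C^1$ topology. The Meyers--Serrin mollification gives a smooth map $h$ with the same properties. The linear homotopy between $g$ and $h$ is a proper map into $\B G$, so $h$ has degree one. Its Jacobian being positive, $h$ is a diffeomorphism onto $\B G$.
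\end{proof}

\subsection{Harmonic maps and extension results}
Let $D$ be a Jordan domain and $d_D=\dist(\cdot,\partial D)$. We will use the following classical facts.
\begin{itemize}
\item[(F1)] (Rad\'o--Kneser--Choquet and Heinz, see~\cite[Chapters 3 and 4]{Du}.) The harmonic extension $g$ of a homeomorphism of $\partial D$ onto the boundary of a bounded convex domain is a homeomorphism of the closures and a diffeomorphism in $D$. If the convex domain is the unit disc and $g(x_0)=0$, then $|Dg(x_0)|\ge c/d_D(x_0)$. (One passes from the disc to $D$ by the Riemann map and Koebe's theorem.)
\item[(F2)] (Beurling, see~\cite[Chapter III]{GM}.) Let $x\in D$, $L>1$ and $B=B(x,Ld_D(x))$. If $w$ is harmonic in $D\cap B$, bounded by $1$ and zero on $\partial D\cap B$, then $|w(x)|\le CL^{-1/2}$.
\item[(F3)] (Hardy's inequality~\cite{An,Le}.) For $q\ge2$ and $w\in W^{1,q}_0(D)$ one has $\int_D|w/d_D|^q\le C(q)\int_D|Dw|^q$.
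\item[(F4)] (Smooth Schoenflies theorem, see~\cite[Chapters 8 and 9]{Hi}.) Let $k$ be a homeomorphism between simply connected planar domains which is a diffeomorphism outside a compact set. Then $k$ coincides, outside a larger compact set, with a diffeomorphism between the same domains.
\end{itemize}

\begin{lemma}\label{harm}
Let $\varphi\in C^0(\overline D;\R^2)\cap W^{1,2p}$, $|\varphi|\le4$, and let $g$ be the harmonic extension of $\varphi|_{\partial D}$. For $\eta>0$ let $Y=\{|g-\varphi|>\eta\}\cup\{\dist(\varphi,\varphi(\partial D))>\eta\}$. Then
\[
\int_Y\E(g)\le C\int_Yd_D^{-2p}\le C(\eta)\int_D|D\varphi|^{2p}\,.
\]
\end{lemma}
\begin{proof}
The first inequality is the interior estimate for bounded harmonic functions. For the second set in the definition of $Y$, apply~(F3) to $\dist(\varphi,\varphi(\partial D))$. If $p=1$, the first set is handled by~(F3) applied to $g-\varphi$, together with the Dirichlet principle.

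Let $p>1$. Fix $x\in D$ and write $d=d_D(x)$, $B=B(x,Ld)$. Let $g'$ be harmonic in $D\cap B$ with boundary values $\varphi$. By~(F2) we can fix $L=L(\eta)$ so that $|g(x)-g'(x)|\le\eta/2$. Let $\mathcal M$ be the maximal function of $|D\varphi|^2\mathbf 1_D$. The mean value property, the Poincar\'e inequality in $W^{1,2}_0(B)$ and the Dirichlet principle give
\[
|g'(x)-\varphi(x)|\le\frac1{\pi d^2}\int_{B(x,d)}|g'-\varphi|+|\varphi-\varphi(x)|\le C(L)\,d\,\mathcal M(x)^{1/2}\,.
\]
Hence $d_D^{-2p}\le C(\eta)\mathcal M^p$ where $|g-\varphi|>\eta$, and the maximal theorem concludes the proof.
\end{proof}

\section{Smoothing on the flat balls}\label{sec:flat}

Let $f:\Omega\to\B\Omega$ be an orientation preserving homeomorphism of class $W^{2,p}_{\rm loc}$. We fix a set $E$, closed in $\Omega$, with the following properties. Its points are Lebesgue points of $Df$, the restriction $Df|_E$ is continuous and never zero, and
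\begin{equation}\label{E}
e_f(B(x,r))=O(r)\quad\text{as $r\to0$, locally uniformly for $x\in E$.}
\end{equation}
We set $U=\Omega\setminus E$ and $d(x)=\min\{1,\dist(x,\R^2\setminus U)\}$. This section is devoted to the following result.

\begin{prop}\label{first}
For every $\eta\in(0,1)$ there are $C,c>0$, depending only on $p$ and $\eta$, with the following property. If $\|D^2f\|_{L^p(U)}<\delta$, then there are a homeomorphism $h:\Omega\to\B\Omega$ and a totally disconnected set $F\subseteq U$, closed in $\Omega$, such that:
\begin{itemize}
\item[(i)] $h-f\in W^{2,p}_0(\Omega)$, $\|h-f\|_{W^{2,p}}\le C\delta$, and $h$ is a diffeomorphism on $\Omega\setminus F$;
\item[(ii)] setting $H=|D^2f|+|D^2h|$, if $B=B(x,r)$, $r\le d(x)/10$ and $[H]_B<c|A_h(B)|$, then $B/16$ does not meet $F$, and $|Dh-Dh(x)|\le\eta|Dh(x)|$ on $B/16$.
\end{itemize}
\end{prop}

\subsection{The modification on a single ball}

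\begin{lemma}\label{local}
For every $\kappa\in(0,1)$ there are $\eps_1,C>0$ such that the following holds. Let $f_0\in W^{2,p}_{\rm loc}$ be monotone, and let $B$ be a ball of radius $r$ such that $20B\Subset\Omega$ is $\eps_1$-flat for $f_0$. Write $A=A_{f_0}(20B)$ and $e=e_{f_0}(20B)$. Then there is a monotone map $g\in W^{2,p}_{\rm loc}$ such that:
\begin{itemize}
\item[(i)] $g=f_0$ outside a compact subset of $20B$, $g(20B)\subseteq f_0(20B)$, and $e_g(20B)\le Ce$;
\item[(ii)] $g\in C^1(B)$ and $|Dg-A|\le Ce$ in $B$;
\item[(iii)] if $z\in20B$ and $f_0\in C^1(B(z,\kappa r))$, then $g$ is $C^1$ near $z$, and
\[
|Dg(z)-A|\le Ce+C\sup\nolimits_{B(z,\kappa r)}|Df_0-A|\,.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Up to similarities, we can assume that $B=B(0,1)$, that $A=\diag(1,\lambda)$ with $|\lambda|\le1$, and that $f_0(z)-Az$ has norm at most $Ce$ in $W^{2,p}(20B)$.

\step{I}{The case $|\lambda|>C_0e$.}
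Let $g=f_0^\sharp$ be given by Lemma~\ref{square}. If $C_0$ is large, then $|Dg-A|\le|\lambda|/2$ in $\Int Q$, so $g$ is injective on $Q$. The points of $g(\Int Q)$ have non-zero degree, hence they belong to $f_0(Q)$. Thus Lemma~\ref{glue} applies, and we are done. From now on $|\lambda|\le C_0e$.

\step{II}{Opening along two lines.}
Let $\zeta_1\in C^\infty_c((-12,12);[0,1])$ equal $1$ on $[-11,11]$. Let $\zeta_2\in C^\infty_c((-1,1))$ satisfy $|\zeta_2|<\kappa$, $\zeta_2'\le1$, and $\zeta_2(t)=t$ for $|t|\le\kappa/2$. For $y^\pm\in\pm(5,6)$ we set
\[
T(x,y)=\Big(x,\ y-\zeta_1(x)\big(\zeta_2(y-y^-)+\zeta_2(y-y^+)\big)\Big)\,,\qquad f_1=f_0\circ T=(u,v)\,.
\]
The map $T$ is a uniform limit of diffeomorphisms, so $f_1$ is monotone. Writing $y=y^\pm+t$ and integrating first in $y^\pm$, we find
\[
\iint\|w\circ T\|^p_{W^{2,p}(20B)}\,dy^-dy^+\le C\|w\|^p_{W^{2,p}(20B)}
\]
for smooth $w$, and then for every $w\in W^{2,p}$. We apply this to $w=f_0-A$, and we note that $A(T-{\rm Id})$ has $C^2$ norm at most $C|\lambda|$. Hence we can choose $y^\pm$ so that $\|f_1-A\|_{W^{2,p}(20B)}\le Ce$, and so that $f_0-A$ has $W^{2,p}$ norm at most $Ce$ on the segments $[-12,12]\times\{y^\pm\}$. The images of these segments are then the graphs of two functions $\gamma^\pm$ with $\|\gamma^\pm\|_{W^{2,p}}\le Ce$. Moreover, $f_1(x,y)=f_0(x,y^\pm)$ for $|x|\le11$ and $|y-y^\pm|\le\kappa/2$.

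\step{III}{Collapsing onto the lower graph.}
Let $D_0=[-10,10]\times[y^-,y^+]$ and $|s|\le9$. The set $L_s=\{u=s\}\cap D_0$ meets $\partial D_0$ in exactly two points $a^\pm$, one on each horizontal side. Computing the winding number of $f_1(\partial D_0)$ along $\{s\}\times\R$, we deduce from~\eqref{deg} that $\gamma^-(s)\le\gamma^+(s)$, and that $f_1(L_s)$ is the segment $\B I_s=\{s\}\times[\gamma^-(s),\gamma^+(s)]$.

We claim that $f_1^{-1}(\B I)\cap D_0$ is connected when $\B I$ is $\B I_s$ or one of its points. Suppose that this set splits into two non-empty compact parts. Since $f_1^{-1}(\B I)$ is connected, both parts meet $\partial D_0$. So one contains $a^-$ and the other $a^+$, which forces $\B I=\B I_s$. But $L_s$ separates the vertical sides of $D_0$, hence it has a component joining the horizontal ones. This contradiction proves the claim.

Let $\chi\in C^\infty_c((-8,8);[0,1])$ equal $1$ on $[-5,5]$. Let $\alpha$ be smooth and non-increasing, with $\alpha=1$ for $y\le y^+$ and $\alpha=0$ for $y\ge y^++\kappa/4$. On $D=[-10,10]\times[y^-,y^++\kappa/2]$ we define
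\[
f_2=\big(u,\ v-\chi(u)\alpha(y)(v-\gamma^-(u))\big)\,,
\]
and we let $f_2=f_1$ elsewhere. Then $f_2=f_1$ near $\partial D$, and $f_2(D)\subseteq f_1(D)$.

Consider a fibre of $f_2$ over a point with abscissa $|s|\le9$; the other fibres are unchanged. Its intersection with $D_0$ is connected by the claim, and its intersection with $\overline{D\setminus D_0}$ is a vertical segment. On $\{u=s\}$, the second component of $f_2$ does not exceed its value at $a^+$ in $D_0$, and it is at least this value in $D\setminus D_0$. So, if both intersections are non-empty, both contain $a^+$. By Lemma~\ref{glue}, $f_2$ is monotone. Finally, $\|f_2-A\|_{W^{2,p}(20B)}\le Ce$ by Lemma~\ref{comp}, and $f_2$ satisfies~(iii) by the chain rule.

\step{IV}{Conclusion.}
In $4B$ we have $f_2=(u,\gamma^-(u))$. We apply Lemma~\ref{square} to $u$, with the sides of $Q$ at $45^\circ$ from the axes. We let $g=(u^\sharp,\gamma^-(u^\sharp))$ in $4B$, and $g=f_2$ elsewhere. Since $Du^\sharp$ is close to $(1,0)$ in $\Int Q$, the function $u^\sharp$ is strictly increasing in $Q$ in both directions $(1,\pm1)$. Hence its level sets in $Q$ are connected. Its extreme values are taken at two corners, so $u^\sharp(Q)\subseteq u(Q)$. Thus $g$ is monotone by Lemma~\ref{glue}, and (i)--(iii) follow from Lemmas~\ref{square} and~\ref{comp}.
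\end{proof}

\subsection{Proof of Proposition~\ref{first}}

\begin{proof}
Let $\eps>0$ be small, depending on $p$ and $\eta$. In Steps~I and~II the constants do not depend on $\eps$.

\step{I}{The scale function $\rho$ and the set $F$.}
For each ball $B=B(z,r)$ with $r\le d(z)/10$ which is $\eps$-flat for $f$, let $Q_B$ be the square given by Lemma~\ref{square} for $B/4$. We set
\[
\rho(x)=\tfrac12\sup\nolimits_B\dist(x,\R^2\setminus Q_B)\,,\qquad V=\{\rho>0\}\,,\qquad F=U\setminus V\,.
\]
The function $\rho$ is $\frac12$-Lipschitz, $\rho\le d/20$, and
\begin{equation}\label{rho}
\rho(z)\ge r/8\quad\text{whenever $B(z,r)$ is $\eps$-flat and $r\le d(z)/10$.}
\end{equation}
For $x\in V$ write $A(x)=A_f(B(x,\rho(x)))$ and $e(x)=e_f(B(x,\rho(x)))$. By Lemma~\ref{square}(i), $e(x)<C\eps|A(x)|$.

If $z\in U$ is close enough to a given point of $E$, then $B(z,d(z)/10)$ is $\eps$-flat by~\eqref{E}, and so $\rho(z)\ge d(z)/80$. Hence $G=E\cup V$ is open, and $F=\Omega\setminus G$ is closed in $\Omega$. Moreover, by~\eqref{E} and~\eqref{SP},
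\begin{equation}\label{cont}
e(z)\to0\quad\text{and}\quad A(z)\to Df(x)\qquad\text{as }V\ni z\to x\in E\,.
\end{equation}

By~\eqref{rho}, no small ball centred in $F$ is $\eps$-flat. Thus $Df=0$, and then $D^2f=0$, a.e.\ in $F$. For these balls,~\eqref{SP} also gives
\[
\diam f(B)\le C\eps^{-1}|B|^{1-1/p}\|D^2f\|_{L^p(B)}\,.
\]
Cover a compact subset of $F$ by such balls, with bounded overlap and inside an arbitrarily small neighbourhood of it. H\"older's inequality then gives $\mathcal H^1(f(F))=0$. In particular, $F$ is totally disconnected.

\step{II}{A monotone map which is $C^1$ in $G$.}
For $\theta\le1/400$, choose balls $B_i=B(x_i,\theta\rho(x_i))$ such that the $B_i/10$ are disjoint and the $B_i/2$ cover $V$. They can be divided into $N$ families, with $N$ a purely geometric constant, so that in each family the balls $20B_i$ are disjoint. We fix $\theta=1/(400N)$ and $\kappa=1/(16N)$. Let $f^0=f$, and let $f^n$ be obtained from $f^{n-1}$ by applying Lemma~\ref{local} in all the balls of the $n$-th family.

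To see that this is possible, let $x\in V$ and $B^n=B(x,(\frac12-100n\theta)\rho(x))$. If $20B_i$ meets $B^n$ and $n\ge1$, then $\rho(x)/2\le\rho(x_i)\le2\rho(x)$ and $20B_i\subseteq B^{n-1}$. By induction, Lemma~\ref{local}(i) and the Poincar\'e inequality give
\begin{equation}\label{ind}
|A_{f^n}(B^n)-A(x)|+e_{f^n}(B^n)\le Ce(x)\qquad\text{for }0\le n\le N\,.
\end{equation}
Taking $x=x_i$, we obtain the required flatness if $\eps$ is small.

At each stage the modifications add up in $W^{2,p}_0(V)$, and hence uniformly. Moreover, $f^n(x)\in f(B(x,\rho(x)))$ for $x\in V$. So each $f^n$ is a proper map into $\B\Omega$, and it is monotone. The map $g=f^N$ satisfies $\|g-f\|_{W^{2,p}}\le C\delta$, $g=f$ outside $V$, and $g(V)\subseteq f(V)$.

Let $x\in B_i/2$, with $B_i$ in the $n$-th family, and let $r=\theta\rho(x)$. By Lemma~\ref{local}(ii) and~\eqref{ind}, $f^n$ is $C^1$ in $B(x,r/4)$ and $|Df^n-A(x)|\le Ce(x)$ there. By Lemma~\ref{local}(iii), each later stage preserves this property, with a larger $C$ and with the radius reduced by $2\kappa r$. Hence $g\in C^1(V)$ and
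\[
|Dg(x)-A(x)|\le Ce(x)\le C\eps|A(x)|\,.
\]
Since $Dg=Df$ a.e.\ in $E$,~\eqref{cont} shows that $g\in C^1(G)$ and that $Dg\ne0$ in $G$.

\step{III}{Conclusion.}
Since $f$ is injective, $G=g^{-1}(f(G))$. Let $h:G\to f(G)$ be given by Lemma~\ref{rankone}, and set $h=f$ on $F$. Then $h-g\in W^{2,p}_0(G)$, so $h$ is a continuous bijection of $\Omega$ onto $\B\Omega$, and (i) holds. Moreover, $|Dh(x)-A(x)|\le C\eps|A(x)|$ in $V$. By~\eqref{SP}, $|A(z)-A(x)|\le C\eps|A(x)|$ when $|z-x|<\rho(x)/2$. So, for small $\eps$, we have $|Dh-Dh(x)|\le\eta|Dh(x)|$ in $B(x,\rho(x)/2)\subseteq V$.

It remains to show that $\rho(x)\ge r/8$ for a ball $B$ as in~(ii). If not, $B(z,\rho(z))\subseteq B$ for every $z\in B/2$. We know that $|Dh(z)|\le2|A(z)|$ in $V$ and that $Dh=0$ a.e.\ in $F$. Since $\rho$ is $\frac12$-Lipschitz, Fubini's theorem gives $\int_{B/2}|Dh|\le C\int_B|Df|$. By~\eqref{SP},
\[
|A_h(B)|\le C|A_f(B)|+C[H]_B\,.
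\]
If $c$ is small, it follows that $B$ is $\eps$-flat for $f$. This contradicts~\eqref{rho}.
\end{proof}

\section{Removing the singular set}\label{sec:rem}

In this section we prove the following result.

\begin{prop}\label{second}
There are $\eta$ and $C$, depending only on $p$, with the following property. Let $h$, $F$ and $H$ be given by Proposition~\ref{first} for this $\eta$, and let $W\Subset U$ be open, with $\partial W\cap F=\emptyset$. Then there is a diffeomorphism $g:W\to h(W)$, equal to $h$ outside a compact subset of $W$, such that
\[
\int_W|D^2g|^p\le C\int_WH^p\,.
\]
\end{prop}

\subsection{Tiles and strips}
In this subsection and in the next one, $k=(u,v)$ is a uniformly continuous, orientation preserving homeomorphism defined on a bounded open set $W$. The coordinates in the target are called $(s,\tau)$. We fix parameters $a,M>0$ and $0<\eps\le\min\{a,1/a\}/1000$, and we let
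\[
R=[-6,6]\times[-a,a]\,,\qquad R^*=[-20,20]\times[-10a,10a]\,.
\]

\begin{defin}[Tile]
A \emph{tile} with parameters $(a,\eps,M)$ is a similarity $\xi\mapsto S(\xi)$ such that $S(R)\subseteq W$, the map $k$ is a diffeomorphism near $S(R)$, and
\[
\|u\circ S-\xi_1\|_{C^1(R)}\le\eps\,,\qquad\|v\circ S\|_{C^1(R)}+\|D^2(k\circ S)\|_{L^p(R)}\le M\,.
\]
It is \emph{level} if moreover $\|v\circ S-b-\lambda\xi_2\|_{C^1(R)}\le\eps$ for some $b\in\R$ and $\lambda\in[0,1]$. Its \emph{band} is the set $k(S(R))\cap\{|s|\le5\}$.
\end{defin}

The band is foliated by the images of the segments $\{\xi_2={\rm const}\}$. These are smooth graphs over $[-5,5]$, increasing with $\xi_2$, and we call \emph{middle graph} the one with $\xi_2=0$. By uniform continuity tiles cannot be arbitrarily small, so a family of tiles with disjoint bands is finite.

The middle graphs of such a family cut $[-5,5]\times\R$ into closed \emph{strips}. The halves of bands contained in a strip are its \emph{collars}. On each strip we define
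\[
t=1-|\xi_2|/a\quad\text{on the collars,}\qquad t=0\quad\text{elsewhere.}
\]
We use the same letter for $t\circ k$. On the counter-image of a collar this function is affine, and $|Dt|\le C(a)|Du|$.

\begin{defin}[Protected point]
Let $\mathcal T$ be a class of tiles. A point $x$ is \emph{protected} if there is a similarity $S$ with the following properties: $x\in S([-6,6]\times\{0\})$, the map $k$ is a diffeomorphism near $S(R^*)$, $\|u\circ S-\xi_1\|_{C^1(R^*)}\le\eps$, and the two similarities $S^\pm=S(\,\cdot\pm(0,5a))$ belong to $\mathcal T$.
\end{defin}

\begin{lemma}\label{strips}
Consider the strips of a maximal subfamily of $\mathcal T$ with disjoint bands. If $x$ is protected, then every strip containing $k(x)$ is contained in $k(S(R^*))$.
\end{lemma}
\begin{proof}
By maximality, the band of $S^\pm$ meets the band of a tile $T^\pm$ of the family. Since $k$ is injective, $S^\pm(R)$ meets $T^\pm(R)$. Comparing $Du$ at a common point, we see that the linear part of $S^{-1}\circ T^\pm$ is within $3\eps$ of the identity. Hence $T^\pm(R)\subseteq S([-20,20]\times\pm[a,9a])$. So $k(x)$ lies strictly between the bands of $T^-$ and $T^+$. These two bands, and the region between them, are contained in $k(S(R^*))$.
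\end{proof}

\subsection{Squeezing a strip}
Let $\B S\subseteq k(W)$ be a bounded strip, and let $D=k^{-1}(\B S)$. By Fubini's theorem, one of the graphs of the lower collar with $0<t<1/10$ is the graph of a smooth function $\gamma$ with $\|\gamma\|_{W^{2,p}}\le C(a,M)$.

We fix two smooth monotone functions $\alpha,\mu_0:[0,1]\to[0,1]$. The first equals $1$ on $[0,\frac25]$ and $0$ on $[\frac35,1]$. The second equals $0$ on $[0,\frac35]$ and $1$ on $[\frac45,1]$. Let $\chi\in C^\infty_c((-4,4);[0,1])$ equal $1$ on an interval $I$, and let $\psi_0$ be smooth and non-decreasing, with $\psi_0(s)=s$ outside $I$. To a pair of functions $(\psi,\mu)$ we associate the map of $\B S$ given by
\begin{equation}\label{Theta}
\begin{gathered}
\Theta(s,\tau)=\big(\tilde s,\ \gamma(\tilde s)+\nu\,(\tau-\gamma(s))\big)\,,\\
\tilde s=s+\alpha(t)(\psi(s)-s)\,,\qquad\nu=1-\chi(s)(1-\mu(t))\,.
\end{gathered}
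\end{equation}
We write $\Theta_j$ and $\nu_j$ when the pair is $(\psi_j,\mu_j)$.

\begin{lemma}\label{squeeze}
Let $\psi_j(s)=(1-1/j)\psi_0(s)+s/j$. There are $\mu_j\to\mu_0$ in $C^2$ such that each $\Theta_j$, $j\ge1$, is a diffeomorphism of $\B S$ equal to the identity near $\partial\B S$. Moreover, $\Theta_j\to\Theta_0$ in $C^2(\B S)$.
\end{lemma}
\begin{proof}
Let $\beta>0$ be smooth and non-decreasing, constant on $[0,\frac15]$, with $\beta'=N\beta$ on $[\frac25,\frac35]$. Set $\mu=\mu_0+\delta(1-\mu_0)\beta$, which is positive and non-decreasing for small $\delta>0$. Let $\sigma=\tau-\gamma(s)$. Then $\sigma\,\partial_\tau t>0$ on the compact set $\{t\ge\frac15\}$, and the Jacobian of $\Theta$ is $J(\tilde s,\nu\sigma)$.

Where $s\notin I$ or $t\ge\frac35$, this Jacobian equals $\nu+\chi\mu'\sigma\,\partial_\tau t>0$. Where $t\le\frac25$, it is the same quantity multiplied by $\psi_j'>0$. In the remaining region $\nu=\mu(t)$, and the Jacobian is
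\[
\mu\,\Big(J(\tilde s,\sigma)+N(1-\alpha+\alpha\psi_j')\,\sigma\,\partial_\tau t\Big)\,.
\]
This is positive for $N=N(j)$ large. We then choose $\delta=\delta(j)$ so that $\|\mu-\mu_0\|_{C^2}\le1/j$. Extended as the identity, $\Theta_j$ is a proper local diffeomorphism of the plane, hence a diffeomorphism.
\end{proof}

\begin{lemma}\label{cost}
Let $k_0=(u_0,v_0):D\to\B S$ be a homeomorphism equal to $k$ on $\{t\ge\frac15\}$. Let $X$ be a finite union of sets $I'\times[0,1]$ or $I'\times[\frac25,1]$, with $I'\subseteq[-4,4]$ closed intervals, and let $X'$ be its $\kappa$-neighbourhood, $\kappa\le1/20$. Call $D_X=\{(u_0,t)\in X\}$, and define $D_{X'}$ likewise. If $k_0$ is smooth on $D_{X'}$, then
\[
\int_{D_X}\E(\Theta_0\circ k_0)\le C\int_{D_{X'}}\E(u_0)+C\int_{D_X\cap\{\nu_0\circ k_0>0\}}\E(v_0)\,,
\]
where $C$ depends on $a$, $M$, $\kappa$ and the $C^2$ norms of $\psi_0$ and $\chi$ on $[-5,5]$.
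\end{lemma}
\begin{proof}
Let $\tilde u$ be the first component of $\Theta_0\circ k_0$. The cut-off functions of $t$ vary only where $k_0=k$, and there $t$ is affine with $|Dt|\le C|Du_0|$. So $\E(\tilde u)\le C\E(u_0)$. By the chain rule, all the terms of $\E(\Theta_0\circ k_0)$ are bounded pointwise as required, except for $|\gamma''(w)|^p|Dw|^{2p}$ with $w=u_0$ and $w=\tilde u$. These two are needed only for $t\le\frac45$, since $\Theta_0$ is the identity for $t\ge\frac45$. We bound them by Lemma~\ref{comp} with $\zeta=\tilde\zeta(u_0,t)$. Here $\tilde\zeta$ equals $1$ on $X\cap\{t\le\frac45\}$, is supported in $X'\cap\{t<1\}$, and does not depend on $t$ for $t\le\frac15$.
\end{proof}

The next lemma makes $k$ smooth over a vertical band which crosses the strip. Outside the collars, it uses only first order information on $k$.

\begin{lemma}\label{bridge}
There are absolute constants $a_0\ge10$ and $\eps_0\le1/(1000a_0)$ such that the following holds if $a=a_0$ and $\eps\le\eps_0$. Let $u^\flat\in C^0(D)\cap W^{1,2p}$ satisfy $|u^\flat-u|\le1/20$, and set
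\[
K=\int_D|Du^\flat|^{2p}+\int_{D\cap\{t>0\}}\E(k)\,.
\]
There is a sequence of homeomorphisms $k^j:D\to\B S$, equal to $k$ near $\partial D$, with the following properties, where $C=C(M)$.
\begin{itemize}
\item[(i)] The map $k^j$ is smooth over $\{|s|<\frac14\}$. For large $j$, the integral of $\E(k^j)$ on the counter-image of this set is at most $CK$.
\item[(ii)] On $\{|u|<\frac14,\ t\ge\frac15\}$ one has $k^j=(u,\gamma(u)+\mu_j(t)(v-\gamma(u)))$. Each point of $\B S\cap\{|s|<\frac14\}$ outside the graph of $\gamma$ belongs, for large $j$, to $k^j(\{|u|<\frac14,\ t>\frac35\})$.
\item[(iii)] The $k^j$ converge uniformly to a map $k^\infty$, equal to $k$ near $\partial D$. If $k\in W^{1,2p}$, then $k^\infty\in W^{1,2p}$ and $\int_D|Dk^\infty|^{2p}\le CK+C\int_D|Dk|^{2p}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D'=D\cap\{|u|\le2\}$, and let $w$ be harmonic in $\Int D'$ with $w=u$ on $\partial D'$. The function $u|_{\partial D'}$ is the first component of a homeomorphism onto the boundary of a rectangle. So $Dw\ne0$ by~(F1).

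\step{I}{Gluing $w$ and $u$.}
In each collar we use the coordinates $\xi$ of the tile. The harmonic function $w-\xi_1$ is bounded by $5$, and by $\eps$ where $|u|=2$ or $t=1$. By the maximum principle,
\[
|w-\xi_1|\le\eps+C\exp(-at/2)\cos(\xi_1/2)\,.
\]
So we can fix $a_0$ and $\eps_0$ such that, for $\frac1{10}\le t\le\frac15$, one has $|w-u|\le\frac1{10}$, and also $\partial w/\partial\xi_1>0$ where $|\xi_1|\le\frac32$. Let $w^*=u+\alpha_1(t)(w-u)$, where $\alpha_1$ decreases smoothly from $1$ to $0$ in $[\frac1{10},\frac15]$, and let $P=\{x\in D':|w^*|\le1\}$.

The function $w^*$ is smooth on $P$ and has no critical points there. Its level curves in $P$ meet each horizontal segment of a collar with $t\ge\frac1{10}$ exactly once. Hence a closed level curve would lie, together with its interior, in the region where $w^*$ is harmonic, which is impossible. Each level set is therefore one arc joining the two middle graphs, and $w^*:P\to[-1,1]$ is a trivial fibration.

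Choose a smooth function $v^*$ on $P$, with positive derivative along these arcs, and equal to $v$ for $t\ge\frac15$. Then $(w^*,v^*)$ is a diffeomorphism of $P$ onto $\B S\cap\{|s|\le1\}$. We let $k_0=(w^*,v^*)$ on $P$, and $k_0=k$ where $|u|\ge2$ or $t\ge\frac15$. Two Jordan domains are left, and on them we extend $k_0$ by the topological Schoenflies theorem.

\step{II}{The energy of $w^*$.}
We apply Lemma~\ref{harm} in $\Int D'$ to $\varphi=(u^\flat,t)$, with $\eta=1/4$. The first component $w^\flat$ of the harmonic extension is within $1/20$ of $w$, so $|w^\flat|\le1.2$ on $P\cap\{t\le\frac15\}$. At each point of this set, either $|w^\flat-u^\flat|>1/4$ or $|u^\flat|\le1.45$. On $\partial D'$, instead, $|u^\flat|\ge1.95$ or $t=1$. Hence $P\cap\{t\le\frac15\}\subseteq Y$. Since $\E(w)\le Cd_{D'}^{-2p}$, we get $\int_P\E(w^*)\le CK$.

\step{III}{Conclusion.}
Take $I=[-3,3]$, and let $\psi_0$ be odd, with $\psi_0(s)=s$ on $[0,\frac14]$ and $\psi_0=2$ on $[1,\frac52]$. We set $k^j=\Theta_j\circ k_0$ and $k^\infty=\Theta_0\circ k_0$. Each $\Theta_j$ preserves the set $\{|s|<\frac14\}$. So~(i) follows from Lemma~\ref{squeeze} and from Lemma~\ref{cost} with $X=[-\frac14,\frac14]\times[0,1]$. Property~(ii) is read from~\eqref{Theta}, since $\mu_j\to0$ on $[0,\frac35]$. Finally, on $\{t\le\frac25,\ |u|\le\frac52\}\setminus P$ the map $k^\infty$ is locally constant, so it does not depend on the topological extension. We have $|Dk^\infty|\le C|Dw^*|$ on $P\cap\{t\le\frac15\}$ and $|Dk^\infty|\le C|Dk|$ elsewhere, which gives~(iii).
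\end{proof}

\subsection{Straight points}
Let now $h$ and $W$ be as in Proposition~\ref{second}. Both its conclusion and Proposition~\ref{first}(ii) are invariant when $h$ and $H$ are multiplied by a constant. We will multiply them by a very large one, so that a fine arrival grid becomes a grid of unit size.

\begin{defin}[Straight point]
Let $m\ge2$, $x\in\Omega\setminus F$ and $\ell=\ell(x)=1/|Dh(x)|$. We say that $x$ is \emph{$m$-straight} if $\overline B(x,m\ell)\subseteq\Omega\setminus F$ and
\[
\ell\,|Dh-Dh(x)|\le m^{-2}\quad\text{on }B(x,m\ell)\,,\qquad\ell^{2p-2}\int_{B(x,m\ell)}|D^2h|^p\le\frac1m\,.
\]
\end{defin}

If $m'$ is large enough with respect to $m$ and $x$ is $m'$-straight, then all the points of $B(x,2m\ell)$ are $m$-straight.

\begin{lemma}\label{budget}
Assume that Proposition~\ref{first}(ii) holds with $\eta=m^{-2}$. Let $Z$ be the set of the points of $W$ which are not $m$-straight. If $h$ and $H$ are multiplied by a sufficiently large constant, then $Z\Subset W$, the distance between $h(Z)$ and $\partial h(W)$ is as large as we wish, and
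\[
\int_Z\E(h)\le C(m)\int_WH^p\,.
\]
\end{lemma}
\begin{proof}
Fix a compact neighbourhood $N\subseteq W$ of $F\cap W$. Since $h$ is a diffeomorphism near the closure of $W\setminus N$, we have $Z\subseteq N$ when the constant is large. This gives the first two claims. Let $\Lambda=200m$. For a large constant, each $x\in N$ is the centre of a ball $B=B(x,r)\subseteq W$ with $r\le d(x)/10$ and $\osc_Bh=\Lambda$.

Suppose that $r[H]_B\le c_1$, with $c_1=c_1(m)$ small. By~\eqref{SP}, $r|A_h(B)|\ge\Lambda/3$, so Proposition~\ref{first}(ii) applies. Averaging $Dh$ on $B/16$ we get $|Dh(x)|\ge|A_h(B)|/3$, whence $m\ell\le9mr/\Lambda<r/16$. Moreover, $\ell^{2p-2}\int_B|D^2h|^p\le\pi c_1^p$. Thus $x$ is $m$-straight.

For $x\in Z$ we therefore have $r^{2-2p}\le C\int_BH^p$, and~\eqref{GN} gives $\int_B\E(h)\le C\int_BH^p$. We conclude by the Besicovitch covering theorem.
\end{proof}

Since the images of disjoint segments do not cross, straight points with nearby images share a direction. Call \emph{main direction} at $x$ a unit vector of the form $\ell(x)Dh(x)\omega$, with $|\omega|=1$.

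\begin{lemma}\label{align}
Let $x$ and $x'$ be $m$-straight, with $|h(x)-h(x')|\le20$. Choose orthonormal coordinates in the target whose first axis is a main direction at $x'$. Then there are a rotation $O$ and $\lambda\in[0,1]$ such that $|\ell(x)Dh(x)O-\diag(1,\lambda)|\le o(1)$, where $o(1)$ depends only on $m$ and vanishes as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $A=\ell(x)Dh(x)$ and $A'=\ell(x')Dh(x')$, with main directions $\B e=A\omega$ and $\B e'=A'\omega'$. Since $|A|=1$ and $\det A>0$, it suffices to show that $|A^T\B e'|\ge1-o(1)$. This is clear if the sine of the angle between $\B e$ and $\B e'$ is at most $50/m$. Otherwise, consider the map
\[
(\sigma,\sigma')\mapsto h(x+\sigma\ell(x)\omega)-h(x'+\sigma'\ell(x')\omega')\,.
\]
On $[-m,m]^2$ it is within $21$ of $\sigma\B e-\sigma'\B e'$, which has norm at least $50$ on the boundary. So the map has a zero. Since $h$ is injective, the two segments meet. Comparing $Dh$ at the common point, we get $|A-A'|\le Cm^{-2}$.
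\end{proof}

\subsection{Proof of Proposition~\ref{second}}

\begin{proof}
Let $M_0=100a_0$. We will use constants
\[
c_0\gg\kappa_1\gg\kappa_2\gg\kappa_3\gg a\gg\eps\gg1/m_0\gg1/m_1\gg1/m_2\,,
\]
each depending only on $p$ and on the previous ones, and we set $\eta=m_2^{-2}$. Let $Z_n$ be the set of the points of $W$ which are not $m_n$-straight, so that $Z_0\subseteq Z_1\subseteq Z_2=:Z$. We normalise $h$ as in Lemma~\ref{budget}, in such a way that all the bounded regions used below lie in $h(W)$, and we call $K=\int_Z\E(h)$. It suffices to find a diffeomorphism $g$, equal to $h$ outside $Z$, with $\int_Z\E(g)\le CK$.

We will modify $h$ three times, inside $Z_0$, $Z_1$ and $Z_2$ respectively. Note that, if $x\in W\setminus Z_n$, the modifications which precede the one inside $Z_n$ leave $h$ unchanged in $B(x,2m_0\ell(x))$.

\step{I}{The arrival grid.}
Consider the squares of the unit lattice which lie at distance at most $1$ from $h(Z)$. To each of their vertices $\B P$ we associate a direction $\B e_{\B P}$. It is a main direction at an $m_0$-straight point whose image is within distance $10$ of $\B P$; if there is no such point, it is arbitrary.

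We move the vertices one after the other, by less than $1/10$, so that every side makes an angle of at least $2c_0$ with the lines spanned by the directions of its two endpoints. This is possible, since at each step the forbidden positions have area at most $Cc_0$.

Consider now the two discs $B(\B P\pm3\kappa_1\B e_{\B P}^\perp,\kappa_1)$. If each contains the image of an $m_0$-straight point, we say that $\B P$ is of the \emph{first type}. Otherwise we move $\B P$ to the centre of a disc which does not, and we say that it is of the \emph{second type}. The angles are still at least $c_0$. We have obtained a grid whose cells are convex quadrilaterals, and the interior of their union contains $\overline{h(Z)}$.

In Steps~II and~III we build a homeomorphism $k_1$, which differs from $h$ only in $Z_0\cap\bigcup_{\B P}h^{-1}(B(\B P,5\kappa_1))$, with the following properties.
\begin{itemize}
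\item[(V1)] The map $k_1$ is smooth over $\B V=\bigcup_{\B P}B(\B P,\kappa_2)$, and $\int_{Z\cap k_1^{-1}(\B V)}\E(k_1)\le CK$.
\item[(V2)] There is $k^\flat\in C^0\cap W^{1,2p}$ with $|k^\flat-k_1|\le\kappa_3/20$ and $\int_Z|Dk^\flat|^{2p}\le CK$.
\item[(V3)] On each side issuing from $\B P$, with unit normal $\B n$, there is a point $\B R$ with $\kappa_2/4<|\B R-\B P|<\kappa_2/2$, and there is a similarity $S$ with $k_1(S(0))=\B R$, such that the following holds. On the unit ball, $k_1\circ S-\B R$ is a diffeomorphism with $W^{2,p}$ norm at most $C_1$. It is within $C_1\eps$, in $C^1$, of a map $\beta$ with $\|\beta\|_{C^2}\le C_1$ and $|D(\B n\cdot\beta)(0)|\ge1/C_1$. The constant $C_1$ depends only on $p$, $c_0$, $\kappa_1$ and $\kappa_2$.
\end{itemize}

\step{II}{The vertices of the first type.}
We use coordinates centred at $\B P$, with first axis $\B e_{\B P}$ and unit of length $\kappa_1/(10a_0)$. Let $\mathcal T$ be the class of the level tiles for $h$ with parameters $(a_0,\eps,M_0)$. By Lemma~\ref{align}, the straight points in the two discs provide two such tiles, with disjoint bands, one above and one below $\B P$. We complete them to a maximal family with disjoint bands, and we consider the strips between the two. They lie in $B(\B P,5\kappa_1)$.

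Again by Lemma~\ref{align}, every $m_0$-straight point with image in one of these strips is protected. If a strip contains such an image, then $h$ is smooth over it by Lemma~\ref{strips}, and we leave it alone. The counter-image of each other strip is contained in $Z_0$. There we replace $h$ by the map $k^j$ of Lemma~\ref{bridge}, with $u^\flat=u$ and $j$ large. If $\kappa_2\le\kappa_1/(40a_0)$, then~(V1) and~(V2) follow from parts~(i) and~(iii) of that lemma.

To check~(V3), note that the graphs $\gamma$ of the modified strips have slope at most $2\eps$, so each meets the side at most once. We choose $\B R$ outside them, and we call $x=k_1^{-1}(\B R)$. By Lemma~\ref{bridge}(ii), for large $j$ there are two possibilities.

The first is that $x$ lies in an unmodified strip, with $t\le\frac35$. Then $k_1=h$ on a ball around $x$ of size comparable with that of the adjacent tiles. This ball lies in the region where $h$ is almost affine, by Lemma~\ref{strips}, and we take $\beta$ affine.

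The second is that $x$ lies in a tile, with $t>\frac35$ and $|u|\le\frac18$. In the coordinates $\xi$ of this tile, on the ball of radius $1/20$ around $x$, either $k_1=h$ or $k_1$ is given by the formula in Lemma~\ref{bridge}(ii). Since the tiles are level, $k_1$ is there within $C\eps$, in $C^1$, of a map $(\xi_1,\beta_2(\xi_2))$ with $\|\beta_2\|_{C^2}\le C$. Its $W^{2,p}$ norm is bounded, because $\partial u/\partial\xi_1\ge1/2$.

In both cases $\partial\beta/\partial\xi_1$ is parallel to $\B e_{\B P}$, up to a small error. So the lower bound on $|D(\B n\cdot\beta)|$ comes from the transversality of the side.

\step{III}{The vertices of the second type.}
We rescale $B(\B P,\kappa_1)$ to the unit disc, and we call $D\subseteq Z_0$ its counter-image. Let $g_0$ be the harmonic extension of $h|_{\partial D}$, and let $x_0=g_0^{-1}(0)$. By~(F1) and the interior estimates, $|Dg_0(x_0)|$ is comparable with $1/d_D(x_0)$. After a rotation of the target, there is then a similarity $S$ with $S(0)=x_0$ and
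\[
D(g_0\circ S)(0)=\diag(1,\lambda)\,,\quad0<\lambda\le1\,,\qquad\|g_0\circ S\|_{C^3(B(0,c))}\le C\,.
\]
For a small absolute constant $b$, the horizontal segments of $[-3b,3b]\times[-b,b]$ are sent by $g_0\circ S$ to graphs which cross the square $[-2b,2b]^2$ from left to right.

Let $\omega_0$ be smooth, odd and non-decreasing, with $\omega_0'(0)=1$ and $\omega_0=1$ near $[1,\infty)$. Define $\omega$ on that square as $\omega_0(\xi_2/b)$ on these graphs, as $1$ above them, and as $-1$ below them. Let $\zeta\in C^\infty_c(B(0,1);[0,1])$ equal $1$ near $0$, and take $c_2>0$ with $c_2|D\zeta|\le1/2$. Since $\partial_\tau\omega\ge0$, the map
\[
\Phi(s,\tau)=\big(s,\ \tau+c_2b\,\zeta(s/b,\tau/b)\,\omega(s,\tau)\big)
\]
is a diffeomorphism, equal to the identity outside $B(0,b)$. We set $k_1=\Phi\circ g_0$ in $D$.

We have $D(k_1\circ S)(0)=\diag(1,\lambda+c_2)$, and $k_1\circ S$ has bounded $C^2$ norm in $B(0,b)$. So~(V3) follows from the inverse function theorem, if $\kappa_2$ is small. Moreover, $\E(k_1)\le Cd_D^{-2p}$ in $D$. The set $\{|k_1|\le1/4\}=\{|g_0|\le1/4\}$ is contained in the set $Y$ of Lemma~\ref{harm}, for $\varphi=h$ and $\eta=1/4$. This gives~(V1).

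For~(V2), let $\eta'=\kappa_3/(20\kappa_1)$. Let $T:\R^2\to\R^2$ be $1$-Lipschitz, with $T=0$ on $B(0,\eta')$ and $|T-{\rm Id}|\le\eta'$. We take
\[
k^\flat=h+T(g_0-h)+(k_1-g_0)\,.
\]
Its gradient is at most $2|Dh|+C/d_D$ on $\{|g_0-h|>\eta'\}\cup\{|g_0|\le1/4\}$, and it equals $Dh$ a.e.\ elsewhere. Hence Lemma~\ref{harm} applies again.

\step{IV}{The sides.}
Fix a side of the grid. We use coordinates with unit of length $\kappa_3$, with the origin at an endpoint, and in which the side lies on $\{s=0\}$. We consider tiles for $k_1$ with parameters $(a_0,\eps_0,M)$, where $M$ is large depending on $\kappa_3$.

If $\kappa_3$ and $\eps$ are small, blowing up the map in~(V3) at the origin gives one such tile near each endpoint $\B P$. Its image lies in $B(\B P,\kappa_2)\setminus B(\B P,\kappa_2/8)$. Let $\mathcal T$ consist of these two tiles, and of all the tiles near which $k_1=h$. We complete the two tiles to a maximal subfamily of $\mathcal T$ with disjoint bands, and we consider the strips between the two. Since $\kappa_3\ll\kappa_2$, strips belonging to different sides are disjoint.

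Let $x\in W\setminus Z_1$ have its image in one of these strips. By Lemma~\ref{align} and by the transversality of the side, $|D(\B n\cdot h)(x)|\ge\frac12\sin c_0\,|Dh(x)|$. Hence $x$ is protected. By Lemma~\ref{strips}, over this strip $k_1$ coincides with $h$ and is smooth, and we leave it alone. To each other strip, whose counter-image lies in $Z_1$, we apply Lemma~\ref{bridge}, with $u^\flat$ given by~(V2). On each collar, either $k_1=h$ or the energy is controlled by~(V1).

We do this for all the sides, and we obtain a homeomorphism $k_2$ equal to $h$ outside $Z_1$. Let $\kappa=\kappa_3/40$, and let $\B N$ be the open $10\kappa$-neighbourhood of the union of the sides. Adding over the strips, we find that
\begin{equation}\label{frame}
k_2\text{ is smooth over }\B N\,,\qquad\int_{Z\cap k_2^{-1}(\B N)}\E(k_2)\le CK\,.
\end{equation}

\step{V}{The cells.}
Fix a cell $\B Q$. We use orthonormal coordinates centred at one of its vertices $\B P$, with first axis $\B e_{\B P}$. For $1\le i\le10$, let $\B Q_i$ be the convex set of the points of $\B Q$ at distance at least $i\kappa$ from $\partial\B Q$. Let $\mathcal T$ be the class of the level tiles for $k_2$, with parameters $(a,\eps,M_0)$, near which $k_2=h$. We take a maximal subfamily with disjoint bands. Each band lies between two horizontal lines at distance $3a$.

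Let $\B S$ be a strip. If $k_2^{-1}(\B S\cap\B Q)$ contains a point outside $Z$, this point is protected by Lemma~\ref{align}. Then $k_2$ coincides with $h$ and is smooth over $\B S$, and we leave it alone. We do the same if $\B S\cap\B Q_{10}=\emptyset$, by~\eqref{frame}. So assume that $k_2^{-1}(\B S\cap\B Q)\subseteq Z$ and that $\B S$ meets $\B Q_{10}$. Let $\B A$ be the part of $\B S\cap\B Q$ where $t>0$ or which lies outside $\B Q_{10}$. The map $k_2$ is smooth over $\B A$. We will replace $k_2$, on a compact subset of the interior of $k_2^{-1}(\B S\cap\B Q)$, to get a map $g$ which is smooth over $\B S\cap\B Q$ and satisfies
\begin{equation}\label{cell}
\int_{k_2^{-1}(\B S\cap\B Q)}\E(g)\le C\int_{k_2^{-1}(\B A)}\E(k_2)\,.
\end{equation}

\emph{Case 1: $\B S\subseteq\{|\tau-\tau_0|\le\kappa\}$ for some $\tau_0$.} Let $I_i=\{s:(s,\tau_0)\in\B Q_i\}$, so that $I_{i+1}+[-\kappa,\kappa]\subseteq I_i$. The points of $\B S\cap\B Q_{10}$ have $s\in I_9$, and the points of $\B S$ with $s\in I_2$ belong to $\B Q_1$. By~(F4), we can change $k_2$ over the domain $\{s\in\Int I_8,\ t<\frac15\}$ into a map $k_0$ which is smooth over $\B S\cap\B Q$. We have no estimate for $k_0$ in this domain.

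We take $\psi_0$ constant on $I_7$, $I=I_6$, and $\chi$ supported in $I_5$. Then $\Theta_0$ is the identity for $s\notin I_5$, and it is constant for $s\in I_7$ and $t\le\frac25$. What remains corresponds to
\[
X=\big((I_5\setminus\Int I_7)\times[0,1]\big)\cup\big(I_7\times[\tfrac25,1]\big)\,.
\]
Over the $\kappa/2$-neighbourhood of $X$ we have $k_0=k_2$, and we are in $\B A$. By Lemma~\ref{cost}, $\Theta_0\circ k_0$ satisfies~\eqref{cell}. Since $k_0$ is a fixed smooth map, Lemma~\ref{squeeze} shows that so does $g=\Theta_j\circ k_0$ for large $j$.

\emph{Case 2: there is no such $\tau_0$.} Since $a\ll\kappa$, by moving a point of $\B S\cap\B Q_{10}$ vertically we find $\B P_0\in\B S\cap\B Q_9$ whose height differs by at least $\kappa/2$ from that of every point of the collars. The level curves of $t$ have slope at most $2\eps\ll\kappa$. So, in $\B S\cap\B Q$, the derivative of $t$ along the rays from $\B P_0$ is non-negative.

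The components of $\B S\cap\Int\B Q_8\cap\{t<\frac15\}$ are simply connected, and finitely many of them cover the compact set $(\B S\cap\B Q)\setminus\B A$. Applying~(F4) in these components, we obtain a map $k_0$ which is smooth over $\B S\cap\B Q$. Let $\zeta\in C^\infty_c(\Int\B Q;[0,1])$ equal $1$ on $\B Q_8$ and be non-increasing along the rays from $\B P_0$, with $\|\zeta\|_{C^2}\le C$. One can take a decreasing function of a mollification of the convex function $\dist(\cdot,\B Q_8)$. For $0\le\delta<1$ we set
\[
\Phi_\delta(\B X)=\B P_0+\nu(\B X)(\B X-\B P_0)\,,\qquad\nu=1-(1-\delta)\,\zeta\,(1-\mu_0(t))\,.
\]
The Jacobian of $\Phi_\delta$ is $\nu(\nu+(\B X-\B P_0)\cdot D\nu)\ge\delta^2$, and $\Phi_\delta$ is the identity near $\partial(\B S\cap\B Q)$. So for $\delta>0$ it is a diffeomorphism of $\B S\cap\B Q$. The map $\Phi_0$ is constant on $\B Q_8\cap\{t\le\frac35\}$. Outside this set we are in $\B A$, we have $k_0=k_2$, and $\E(\Phi_0\circ k_2)\le C\E(k_2)$ pointwise. Hence $g=\Phi_\delta\circ k_0$ satisfies~\eqref{cell} for small $\delta$.

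After treating all the strips of all the cells, we have a diffeomorphism $g:W\to h(W)$ equal to $h$ outside $Z$. Recall that $k_2=h$ on the collars used in this step. Adding the estimates~\eqref{cell} and using~\eqref{frame}, we get $\int_Z\E(g)\le CK$, as required.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{A}]
Working on each component, and reflecting if necessary, we can assume that $\Omega$ is connected and that $f$ preserves the orientation. Recall that $D^2f=0$ a.e.\ on $\{Df=0\}$. By the theorems of Lebesgue, Lusin and Egorov, we can choose a set $E$ as in Section~\ref{sec:flat}, a locally finite union of compact sets, such that $\|D^2f\|_{L^p(U)}<\delta$ for $U=\Omega\setminus E$. Let $\eta$ be the constant of Proposition~\ref{second}, and let $h$, $F$ and $H$ be given by Proposition~\ref{first}. Then $\|H\|_{L^p(U)}\le C\delta$.

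The set $F$ is closed in $\Omega$ and totally disconnected. Hence it is the union of disjoint compact sets $F_i$ of diameter less than $1$, forming a locally finite family in $\Omega$. We enclose them in a locally finite family of open sets $W_i\Subset U$, with disjoint closures and diameter less than $1$. We apply Proposition~\ref{second} in each $W_i$, and we let $g=h$ elsewhere. Then $g:\Omega\to\B\Omega$ is a diffeomorphism. By the Poincar\'e inequality in each $W_i$, we have $g-h\in W^{2,p}_0(\Omega)$ and
\[
\|g-h\|^p_{W^{2,p}(\Omega)}\le C\sum_i\int_{W_i}H^p\le C\delta^p\,.
\]
Thus $g-f\in W^{2,p}_0(\Omega)$ has norm at most $C\delta$, with $C$ depending only on $p$. Since $W^{2,p}(\R^2)$ embeds in $L^\infty(\R^2)$ and $\delta$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
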